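\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
\newcommand{\zz}{\mathfrak z}
\newcommand{\ww}{\mathsf w}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\spec}{Spec}

\begin{document}

\title{Semiclassical spectral gap asymptotics for a large system of double-well oscillators: the instanton formula and the mass of the kink}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger operator of a ring of $N$ coupled quartic double-well oscillators. It is a lattice approximation of the $\varphi^4_2$ quantum field Hamiltonian on a circle of length $\ell$. We prove that its spectral gap is given by the one-instanton formula, with an explicit renormalised determinant as prefactor, up to a factor $\exp(O(\ell h^\gamma))$. The estimate is uniform in the lattice spacing and in the length, and no relation between $N$, $\ell$ and the semiclassical parameter $h$ is assumed. In the continuum limit this gives the sharp tunnelling asymptotics of an interacting quantum field. We also prove the Dashen--Hasslacher--Neveu formula for the one-loop mass of the kink, with an error that is uniform as the volume tends to infinity.
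\end{abstract}

\section{Introduction}

This paper is about the tunnel effect in a ring of $N$ quantum particles, each of which moves in the double well $W(y)=\frac14(y^2-1)^2$ and is bound elastically to its two neighbours. The system is described by the operator
\begin{equation}\label{defH}
H=-\frac{h}{2\ve}\Delta+\frac{\ve}{h}V(\phi)-\frac32a\ve\sum_{j=1}^N\phi_j^2,
\qquad
V(\phi)=\sum_{j=1}^N\Big(W(\phi_j)+\frac{(\phi_{j+1}-\phi_j)^2}{2\ve^2}\Big)
\end{equation}
on $L^2(\R^N)$, where $\phi_{N+1}=\phi_1$. Here $h>0$ is the semiclassical parameter, $hH$ is the energy, $\ve$ is the lattice spacing and $\ell=N\ve$ is the length of the ring. The term with $a$ is a counterterm. For fixed $\ve$ one may take $a=0$. If $\ve\to0$ with $\ell$ fixed, and $a$ grows logarithmically at the right rate, then $H$ converges, up to a constant, to the Hamiltonian of the $\varphi^4_2$ quantum field on a circle.

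The spectrum of $H$ is discrete. Its lowest eigenvalue $E_0$ is simple, with a positive, even, normalised eigenfunction $\psi_0$. We study the spectral gap $\lambda=E_1-E_0$. After conjugation with $\psi_0$ it becomes the Poincar\'e constant of the system of diffusions
\begin{equation}\label{sde}
d\xi_j=\frac h\ve\,\partial_j\log\psi_0(\xi)\,dt+\sqrt{h/\ve}\;dB_j,\qquad j=1,\dots,N .
\end{equation}

\medskip
\noindent{\bf Tunnelling in large dimension: heuristics and previous results.}\\[0.1cm]
The energy $V$ has two global minima, $\pm(1,\dots,1)$. The cheapest way to pass from one to the other in imaginary time is for all particles to follow the kink $q(t)=\tanh(t/\sqrt2)$. This path is the instanton. Its action is $\ell M$, where $M=2\sqrt2/3$. The instanton calculus \cite{Co} predicts that $\lambda$ equals $h^{-1/2}e^{-\ell M/h}$ times a prefactor given by the determinant of the fluctuations around this path; for field theories in finite volume see \cite{BZ,Mu}. When $N$ is fixed, the asymptotics of the splitting are classical \cite{Ha,HS1,Si2}.

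The constants in those theorems depend on $N$, and there are two different ways to let $N$ grow. In the \emph{continuum limit} $\ve\to0$ the determinant diverges and has to be renormalised. For spatially cut off $P(\varphi)_2$ Hamiltonians, Aida \cite{Ai} bounded the splitting from above, on the exponential scale, in terms of an Agmon distance. We know of no matching lower bound, and of no result on the prefactor.

In the \emph{thermodynamic limit} $\ell\to\infty$ the gap should close exponentially fast. This is the mechanism proposed by Kac \cite{Ka} for phase transitions. Helffer and Sj\"ostrand \cite{HS2} obtained upper bounds on the splitting in a related model, for dimensions growing at most polynomially in $1/h$. In the field theory, the rate of decay in $\ell$ should be the mass of the quantum kink. Dashen, Hasslacher and Neveu \cite{DHN} computed this mass to one loop in 1974 and found
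\begin{equation}\label{DHN}
\frac Mh+m\Big(\frac1{4\sqrt3}-\frac3{2\pi}\Big),\qquad m=\sqrt{W''(1)}=\sqrt2 .
\end{equation}
On the rigorous side, the phase transition was established in \cite{GJS}, and Bellissard, Fr\"ohlich and Gidas \cite{BFG} showed that the soliton mass is of order $1/h$. Stuart \cite{St} recovered the second term of \eqref{DHN} from the quadratic part of a spatially cut off Hamiltonian, and proved that this part governs the limiting dynamics. To our knowledge \eqref{DHN} has not been proved for the interacting theory in the limit of large volume.

More is known for the Langevin dynamics with energy $V$, whose generator is conjugate to a Witten Laplacian. Di Ges\`u and Le Peutrec \cite{DL} proved the Eyring--Kramers formula for its gap as an upper bound uniformly in $N$, and as an equality for $N\le h^{-\alpha}$ with $\alpha<3/4$. They pointed out that WKB expansions, Agmon estimates and the harmonic approximation are in general not uniform in the dimension. Brooks and Di Ges\`u \cite{BD1,BD2} then obtained the formula in infinite dimension, at fixed length. For transition times in two space dimensions see \cite{BDW}. These works rely on the explicit invariant measure. For \eqref{defH} the measure $\psi_0^2$ is unknown, and the prefactor depends on the whole instanton rather than on one saddle point.

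\medskip
\noindent{\bf Main results}\\[0.1cm]
For $p\in\R$ put
\[
\omega(p)=\Big(m^2+\frac4{\ve^2}\sin^2\frac{\ve p}2\Big)^{1/2},\quad
D(p)=\frac{(\omega-m)(\omega-m/2)}{(\omega+m)(\omega+m/2)},\quad
a_\ve=\frac1{4\pi}\int_{-\pi/\ve}^{\pi/\ve}\frac{dp}{\omega(p)} .
\]
Given $b\ge1$, we call the parameters \emph{$b$-admissible} if $N$ is a power of two and
\[
\ve\le b,\qquad \ell=N\ve\ge1/b,\qquad |a-a_\ve|\le b .
\]
With $p_j=2\pi j/\ell$, the instanton prediction for $\lambda$ is
\begin{equation}\label{defstar}
\lambda_*(\ell)=\Pi\,h^{-1/2}e^{-\ell M/h},\qquad
\Pi=2\Big(\frac{6m^2M\ell}{\pi}\Big)^{1/2}e^{-3ma\ell}\prod_{j=1}^{N-1}D(p_j)^{-1/2}.
\end{equation}
Our first theorem says that this prediction holds in all regimes at once.

\begin{theorem}\label{th1}
There is $\gamma>0$ with the following property. For every $b\ge1$ there is $h_0>0$ such that, for all $h\in(0,h_0]$ and all $b$-admissible parameters,
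\[
\Big|\log\frac{\lambda}{\lambda_*(\ell)}\Big|\le\ell\,h^\gamma .
\]
\end{theorem}

For bounded $\ell$ this gives $\lambda=\lambda_*(1+O(h^\gamma))$ uniformly in $N$. For large $\ell$ we have (see Section~\ref{sec.kink})
\begin{equation}\label{defM1}
\log\Pi=-\ell M_1+O(\log(2+\ell)),\qquad M_1=3ma+\frac1{4\pi}\int_{-\pi/\ve}^{\pi/\ve}\log D(p)\,dp .
\end{equation}
Hence, at fixed small $h$, the gap closes exponentially in $\ell$ at the rate $M/h+M_1+O(h^\gamma)$. This applies in particular to the unrenormalised chain, $a=0$, with any fixed coupling.

The uniformity lets us remove the lattice. Let $\phi$ be $\sqrt h$ times the free field of mass $m$ on $[0,\ell]$, with periodic $(+)$ or antiperiodic $(-)$ boundary conditions. Let $\mc H^\pm_{0}$ be its Hamiltonian, with ground state energy zero, and set
\[
\mc H_\ell^\pm=\mc H_0^\pm+\frac1h\int_0^\ell\wick{W(\phi)-\phi^2}\,dx .
\]
The Wick ordering refers to the vacuum of mass $m$ on the line. Thus $\mc H^+_\ell$ is the double-well $\varphi^4_2$ Hamiltonian on the circle, and $\mc H^-_\ell$ is the Hamiltonian of the sector with one kink.

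\begin{theorem}\label{th2}
For $h\le h_0(b)$ and $\ell\ge1/b$, the spectral gap of $\mc H^+_\ell$ equals $\Pi_\infty h^{-1/2}e^{-\ell M/h}e^{\epsilon}$ with $|\epsilon|\le\ell h^\gamma$, where
\[
\Pi_\infty=2\Big(\frac{6m^2M\ell}{\pi}\Big)^{1/2}
\exp\Big(\frac{3m\ell}{\pi}\sum_{j\ge1}K_0(jm\ell)-\frac32\Big)
\prod_{j\in\Z\setminus\{0\}}\frac{e^{-3m/2\omega(p_j)}}{D(p_j)^{1/2}} .
\]
Here $\omega(p)=(m^2+p^2)^{1/2}$ and $K_0$ is the modified Bessel function.
\end{theorem}

The last theorem is the Dashen--Hasslacher--Neveu formula. It allows the volume to tend to infinity before $h$ tends to zero.

\begin{theorem}\label{th3}
There is $h_0>0$ such that, for every $h\in(0,h_0]$ and every integer $L\ge h^{-3}$,
\[
\Big|\inf\spec\mc H^-_L-\inf\spec\mc H^+_L-\frac Mh-m\Big(\frac1{4\sqrt3}-\frac3{2\pi}\Big)\Big|\le h^\gamma .
\]
\end{theorem}

The exponent $\gamma$ that we obtain is small; the expected value is $1$. We do not prove that the energy difference in Theorem~\ref{th3} converges as $L\to\infty$, only that all its limit points obey the estimate. The restriction on $N$ comes from the use of reflections and dyadic blocks.

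\medskip
\noindent{\bf On the methods}\\[0.1cm]
We work with the Euclidean path integral, and use neither an approximate eigenfunction nor a cluster expansion. The path integral is evaluated only on tori whose sides are small powers of $1/h$. There we combine Nelson's ultraviolet argument \cite{GJ}, the isoperimetric approach to Gaussian large deviations \cite{Le}, and an identity of the type introduced by Lassoued and Mironescu \cite{LM}. Laplace asymptotics for $\varphi^4_2$ on a fixed torus, around the constant minima, were obtained in \cite{GST}.

For the upper bound on $\lambda$ we estimate the rate at which the process \eqref{sde} changes well. The operator describing one passage has Hilbert--Schmidt norm given by a torus with two kinks, and this loses nothing in the prefactor. For long rings we apply the same estimate to each portion of the interface, by means of a chessboard inequality \cite{FILS}. This gives a Peierls argument, in the spirit of \cite{GJS}, that is accurate to one loop.

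For the lower bound we use the symmetry $\phi\mapsto-\phi$. The gap dominates the overlap of the transition kernel with its mirror image. We bound this overlap by inserting a kink between typical boundary values and applying Jensen's inequality, which works for every $\ell$.

\medskip
\noindent{\bf Plan of the paper}\\[0.1cm]
Section~\ref{sec2} collects the basic properties of the model. Section~\ref{sec3} contains the Laplace estimates. The upper and lower bounds of Theorem~\ref{th1} are proved in Sections~\ref{sec4} and~\ref{sec5}. Theorems~\ref{th2} and~\ref{th3} are proved in Section~\ref{sec6}.

\section{Basic properties of the model}\label{sec2}

Throughout, $b$ is fixed, the parameters are $b$-admissible, and $h$ is small in terms of $b$. The constants $c,C>0$ depend only on $b$. When we vary $\ell$, we keep $h,\ve,a$ fixed.

\subsection{Path integrals}

We view $\phi\in\R^N$ as a function on $\Lambda_\ell=\ve\Z/\ell\Z$. Integrals and $L^p$ norms on $\Lambda_\ell$ refer to $\ve$ times the counting measure, and $\nabla_\ve,\Delta_\ve$ are the difference gradient and Laplacian. We also write $\omega$ for the operator $(m^2-\Delta_\ve)^{1/2}$. By subordination, $e^{-t\omega}$ has a positive kernel, so its norm on every $L^p$ is $e^{-mt}$.

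The Wick powers are $\wick{y^2}=y^2-ha$, $\wick{y^3}=y^3-3hay$ and $\wick{y^4}=y^4-6hay^2+3h^2a^2$. Up to a constant, $\wick{W(\phi)}=W(\phi)-\frac32ha\phi^2$. For every $Q\in\R$,
\begin{equation}\label{taylor}
\wick{W(Q+y)}=W(Q)+W'(Q)y+\tfrac12\big(m^2-3(1-Q^2)\big)\wick{y^2}+Q\wick{y^3}+\tfrac14\wick{y^4}.
\end{equation}
Put $P(y)=y^3+\frac14y^4$ and $\eta=\phi-1$. After adding to $H$ a constant that is $\ell$ times a function of $(h,\ve,a)$, we have
\[
H=H_0+\frac1h\int\wick{P(\eta)},\qquad
H_0=-\frac h{2\ve}\Delta+\frac1{2h}\lp\eta,\omega^2\eta\rp-\frac\ell{4\pi}\int_{-\pi/\ve}^{\pi/\ve}\omega(p)\,dp .
\]
Let $\mc E_\ell$ be the ground state energy of $H_0$, and let $a_\ell=\ell^{-1}\sum_{j=0}^{N-1}(2\omega(p_j))^{-1}$. By Poisson summation,
\begin{equation}\label{poisson}
|\mc E_\ell|+|a_\ell-a_\ve|\le Ce^{-c\ell}.
\end{equation}

Let $F\ge0$ be a bounded functional of paths $\phi:[0,\tau]\to\R^N$; events are identified with their indicator functions. We write $K_\tau[F]$ for the operator whose kernel is obtained by inserting $F$ in the Feynman--Kac formula for the kernel $K_\tau$ of $e^{-\tau H}$. The adjoint corresponds to the time reversal of $F$. The law of the stationary solution of \eqref{sde} is
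\[
\mathbf P(F)=e^{\tau E_0}\lp\psi_0,K_\tau[F]\psi_0\rp .
\]
It is dominated by the \emph{weight} $\ww(F)=e^{\tau E_0}\|K_\tau[F]\|$, which is monotone and subadditive in $F$.

The corresponding integral over closed paths, that is, over fields on the torus $\mathbb T_{\tau,\ell}=(\R/\tau\Z)\times\Lambda_\ell$, is
\begin{equation}\label{torus}
Z_{\tau,\ell}[F]=Z^0_{\tau,\ell}\;\E\big[F(1+\eta)e^{-I(\eta)}\big],\qquad
I(\eta)=\frac1h\int\wick{P(\eta)} .
\end{equation}
Here $Z^0_{\tau,\ell}=e^{-\tau\mc E_\ell}\prod_j(1-e^{-\tau\omega(p_j)})^{-1}$, and under $\E$ the field $\eta$ is centred Gaussian with covariance $h\mc L^{-1}$, where $\mc L=-\partial_t^2+\omega^2$.

\begin{lemma}\label{lem.odd}
We have $E_0\le\mc E_\ell+Ch\ell$. The eigenvalue $E_0+\lambda$ has an odd normalised eigenfunction $\psi_1$.
\end{lemma}

\begin{proof}
In the ground state of $H_0$ the interaction has mean $\frac34h\ell(a_\ell-a)^2$. This gives the first claim. The second is an argument of Simon \cite{Si1}. The measure $\mathbf P$ satisfies the FKG inequality. Let $\Sigma=\sum_j\phi_j$, and let $f$ be bounded and $1$-Lipschitz in each variable. Then $\Sigma\pm f$ are increasing, and so
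\[
\mathrm{Cov}\big(f(\phi(0)),f(\phi(t))\big)\le\mathrm{Cov}\big(\Sigma(\phi(0)),\Sigma(\phi(t))\big).
\]
Such $f$ span a dense subspace of $L^2(\psi_0^2)$, and $\Sigma$ is odd. Hence the gap is attained in the odd sector.
\end{proof}

\subsection{Scales and Gaussian estimates}

For a small $\gamma_0>0$ we set
\[
R=\lceil h^{-\gamma_0}\rceil,\qquad T_1=R^5,\qquad T=R^7,\qquad \kappa=h^{1/8}.
\]
We write $f\lesssim g$ if $f\le R^ng$, for an absolute exponent $n$ that does not depend on $\gamma_0$. Only finitely many exponents occur, and we fix $\gamma_0$ so small that $R^n\le h^{-1/1000}$ for all of them. Thus constants and $\log(1/h)$ are $\lesssim1$, while $e^{-cR}$ is smaller than every power of $h$. The theorems will be proved with $\gamma=\gamma_0/2$.

Let $\varrho$ be the number in $[R,2R)$ of the form $2^i\ve$. We call the ring \emph{short} if $\ell\le2\varrho$. It then consists of $k=1$ \emph{row}, and we put $\ell'=\ell$. Otherwise the ring is \emph{long}. We then cut it into $k=\ell/\varrho\ge4$ rows of length $\varrho$, and put $\ell'=2\varrho$. The \emph{small tori} are $\mathbb T_{2\tau,\ell'}$ with $\tau\in\{1,T\}$. Their area is $\lesssim1$.

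For $r'=2^i\ve$, let $A_{r'}$ be the orthogonal projection which averages in space over dyadic blocks of length $r'$. Let $r$ be the largest such length with $r\le h^{100}$, or $r=\ve$ if there is none, and put $A=A_r$. On a small torus let $hv_{r'}$ be the variance of $A_{r'}\eta$ at a point. Define $I^{r'}$ like $I$, with $\eta$ replaced by $A_{r'}\eta$ and the Wick constant $a$ replaced by $a-v_\ve+v_{r'}$. We write $\hat I=I^r$ and $\hat a=a-v_\ve+v_r$. Wick powers of $A\eta$ always refer to $\hat a$. A subscript $\Box$ restricts the integral to the product $\Box$ of a time interval and a row.

We shall use two standard facts \cite{GJ,Le}. First, a polynomial $Y$ of degree at most four in a Gaussian field satisfies
\begin{equation}\label{hyper}
\mathbb P(|Y|\ge u\|Y\|_2)\le Ce^{-c\sqrt u}.
\end{equation}
Second, if $\mathbb P(\mc B)\ge\frac12$, then the Cameron--Martin distance to $\mc B$ exceeds $u$ with probability at most $e^{-u^2/2}$.

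\begin{lemma}\label{lem.gauss}
On a small torus the following hold.
\begin{itemize}
\item[(i)] $v_r+|\hat a|\le C\log(1/h)$, \ $\|Af\|_\infty^2\le v_r\lp f,\mc Lf\rp$, \ and \ $\E\|A\eta\|_\infty\le C\sqrt h\log(1/h)$.
\item[(ii)] $\|I-\hat I\|_2\le h^{24}$, \ $\|I_\Box-\hat I_\Box\|_2\le h^{24}$, \ and \ $\E e^{-2I}\le\exp(h^{-2})$.
\item[(iii)] For every event $F$, \ $Z[F]\le Z^0\big(e^h\,\E[F(1+\eta)e^{-\hat I}]+\exp(-h^{-3})\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
The kernel $G$ of $\mc L^{-1}$ has Fourier coefficients $(p_0^2+\omega(p)^2)^{-1}$. This gives $|v_\ve-a|\le C$ and $v_{r'}\le C\log(2+1/r')$. By the Hausdorff--Young and Parseval inequalities it also gives
\[
\|G(z,\cdot)\|_q\le C\quad(2\le q\le6),\qquad \|G((t,x),\cdot)-G((t,x'),\cdot)\|_2\le C|x-x'|^{1/2}.
\]
The second bound in (i) is the Cauchy--Schwarz inequality for the form $\lp f,\mc Lf\rp$. The third is Dudley's entropy bound, since $A\eta$ consists of at most $h^{-101}$ processes whose increments have variance at most $h^{-101}|t-t'|$.

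Expand $I$ and $I^{r'}$ in Wick powers relative to the true variances. The coefficients are bounded and are the same for both. For $2\le j\le4$, the squared $L^2$ distance between the integrals of the two $j$-th powers is
\[
j!\,h^j\iint\big(G^j-2(A_{r'}G)^j+(A_{r'}GA_{r'})^j\big)\lesssim h^j(r')^{1/2},
\]
where the powers are those of the kernels. For $j\le1$ the distance is zero. So $\|I-I^{r'}\|_2\lesssim(r')^{1/4}$, and the same holds on $\Box$.

Moreover $-I^{r'}\lesssim h^{-1}\log^2(2+1/r')$ pointwise. Choose the dyadic length $r'$ of order $\max(2^{-i},\ve)$ and use \eqref{hyper}. For an absolute $n$ we get
\[
\mathbb P\big(I<-R^nh^{-1}i^2\big)\le C\exp(-R^{-n}2^{i/8}),\qquad i\ge1 .
\]
Summing over $i$ gives the bound on $\E e^{-2I}$. Finally, $\mathbb P(|I-\hat I|>h)\le C\exp(-ch^{-11})$ by \eqref{hyper}, and (iii) follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The kink and its determinant}\label{sec.kink}

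The kink satisfies $q''=W'(q)$ and $\int(\frac12q'^2+W(q))=\int q'^2=M$. Put $U=3(1-q^2)$, so that $\int U=6m$. The P\"oschl--Teller operator $-\partial_t^2+m^2-U$ has spectrum $\{0,\frac32\}\cup[2,\infty)$, and its kernel is spanned by $q'$. Its Jost function is explicit, and by the Jost--Pais formula \cite{Si3},
\begin{equation}\label{jost}
\det\big(1-U^{1/2}(-\partial_t^2+\omega^2)^{-1}U^{1/2}\big)=D\qquad\text{for every number }\omega>m .
\end{equation}
The function $D$ increases with $\omega$. It equals $\frac{\omega^2-m^2}{12m^2}(1+O(\omega-m))$ near $\omega=m$, and $\log D=-3m/\omega+O(\omega^{-3})$ at infinity. Hence $|M_1|\le C$. Comparing the sum of the monotone function $\log D$ with its integral gives \eqref{defM1}.

Let $\tilde q$ be a smooth, odd, nondecreasing function, equal to $1$ on $[R,\infty)$, with $\|\tilde q-q\|_{H^3}\le e^{-cR}$. We need two geometries.
\begin{itemize}
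\item[$n=1$:] $J=J_1=[0,T]$ with Dirichlet conditions, and $Q_s(t)=\tilde q(s-t)$.
\item[$n=2$:] $J=\R/2T\Z$ is the union of $J_1=[0,T]$ and $J_2=[-T,0]$. We put $Q_s(t)=\tilde q(s_1-t)$ on $J_1$ and $Q_s(t)=\tilde q(s_2+t)$ on $J_2$.
\end{itemize}
In both cases $s\in[2R,T-2R]^n$. Put $U_s=3(1-Q_s^2)$ and $e_s=-Q_s''+W'(Q_s)$. Then
\begin{equation}\label{action}
\|e_s\|_\infty\le e^{-cR},\qquad S_s:=\int_{J\times\Lambda_\ell}\tfrac12Q_s'^2+W(Q_s)=n\ell M+O(\ell e^{-cR}).
\end{equation}
As collective coordinates we use $X_i(\phi)=\int_{J_i\times\Lambda_\ell}\phi$. They are linear in $\phi$, and $X_i(Q_s)=\ell(2s_i-T)$.

To regularise the soft modes we introduce the Fourier multiplier $\Xi=(\kappa^2+\Delta_\ve)_+$. Thus $\omega^2+\Xi=\max(\omega^2,m^2+\kappa^2)$. For $\eta$ with covariance $h\mc L^{-1}$ on $J\times\Lambda_\ell$, define
\[
\mc G_s=(2\ell)^n\,\E\Big[\delta(X(\eta))\exp\Big(\frac1{2h}\int U_s\wick{\eta^2}-\frac1{2h}\lp\eta,\Xi\eta\rp\Big)\Big].
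\]
Here $\E[\delta(X)Y]$ means the density of $X$ at $0$ times $\E[Y\,|\,X=0]$.

\begin{lemma}\label{lem.det}
(i) The operator $L_s=-\partial_t^2+m^2-U_s$ on $J$ has $n$ eigenvalues of size $O(e^{-cR})$, and the rest of its spectrum lies in $[1,\infty)$. If $\int_{J_i}f=0$ for all $i$, then $\lp f,L_sf\rp\ge cT^{-1}\|f\|_2^2$.

(ii) For every $\ell\ge1/b$ we have $\mc G_s=\big(\Pi/2\sqrt h\big)^n\exp(O(\ell h^{1/9}))$.
\end{lemma}

\begin{proof}
(i) IMS localisation at scale $R$ shows that $L_s$ has at most $n$ eigenvalues below $1$. The functions $f_i=M^{-1/2}\partial_{s_i}Q_s$ have disjoint supports, and they are normalised zero modes up to $O(e^{-cR})$. This proves the first claim. Since $\int_{J_i}f_j=2M^{-1/2}\delta_{ij}$, the constraints imply that the component of $f$ in the low eigenspace is at most $C\sqrt T$ times the remaining component. This proves the second claim.

(ii) The spatial Fourier modes are independent. For a number $\omega$ with $\omega^2\ge m^2+\kappa^2$, let $B_\omega=U_s^{1/2}(-\partial_t^2+\omega^2)^{-1}U_s^{1/2}$ on $J$. Let $B^\infty_\omega$ be the direct sum of $n$ copies of the operator in \eqref{jost}, centred at the kinks. We have $\|B^\infty_\omega\|\le1-c\kappa^2$ and $\|B^\infty_\omega\|_\HS\le C\omega^{-3/2}$. By the method of images,
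\[
\|B_\omega-B_\omega^\infty\|_\HS\le e^{-cR}\omega^{-3/2},\qquad \tr B_\omega=\frac1{2\omega}\int_JU_s+O(e^{-c\omega R}).
\]
Write $\det_2(1-B)=e^{\tr B}\det(1-B)$. The differential of $\log\det_2(1-B)$ has norm at most $\|(1-B)^{-1}\|\,\|B\|_\HS$. Therefore
\[
\log\det(1-B_\omega)=n\log D+\frac{6mn-\int_JU_s}{2\omega}+O(e^{-cR}\omega^{-3}).
\]

First omit $\delta(X)$ from $\mc G_s$. A mode with $\Xi=0$ contributes $\det(1-B_\omega)^{-1/2}$. Each of the at most $1+C\kappa\ell$ other modes contributes the same expression at $\omega^2=m^2+\kappa^2$, times $e^{O(\kappa^2T)}$. The Wick constant contributes $\exp(-\frac12a\ell\int_JU_s)$. Now $\int_JU_s=6mn+O(e^{-cR})$ and $|a_\ell-a|\le C$. The change in $\sum_{j\ne0}\log D(p_j)$ caused by $\Xi$ is at most
\[
C\sum_{0<|p_j|<2\kappa}\big(1+\log(2\kappa/|p_j|)\big)\le C\kappa\ell .
\]
So the expectation without $\delta(X)$ equals
\[
\Big(\frac{\sqrt{12}\,m}{\kappa}\,e^{-3ma\ell}\prod_{j\ne0}D(p_j)^{-1/2}\Big)^ne^{O(\ell\kappa T)} .
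\]
By (i), under the tilted Gaussian measure $X$ has covariance matrix
\[
h\ell\,\lp1_{J_i},(L_s+\kappa^2)^{-1}1_{J_j}\rp=h\ell\Big(\frac{4\delta_{ij}}{M\kappa^2}+O(T)\Big).
\]
Thus $(2\ell)^n$ times its density at zero is $(\kappa^2\ell M/2\pi h)^{n/2}e^{O(\kappa^2T)}$. We multiply the two expressions and compare with \eqref{defstar}.
\end{proof}

\subsection{A chessboard inequality}

A \emph{block} is the product of a time interval of length $\tau\in\{1,T\}$ and a row. Let $f$ be an event depending on the field in a block. Place the block in $\mathbb T_{2\tau,\ell'}$ and reflect it in time, and also in space if the ring is long. We get $\nu=2$ or $\nu=4$ copies that tile the torus. Let $f^\sharp$ be the intersection of the reflected events, and put
\[
\zz(f)=\Big(Z_{2\tau,\ell'}[f^\sharp]\;e^{2\tau E_0\ell'/\ell}\Big)^{1/\nu}.
\]
By \eqref{poisson} and Lemma~\ref{lem.odd},
\begin{equation}\label{norm}
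Z^0_{2\tau,\ell'}\,e^{2\tau E_0\ell'/\ell}\le
\begin{cases}e^{CR},&\tau=1,\\ 1+\sqrt h,&\tau=T.\end{cases}
\end{equation}

\begin{lemma}\label{lem.chess}
If the $f_i$ depend on blocks with disjoint interiors, then $\ww(\prod_if_i)\le\prod_i\zz(f_i)$. The same is true if all rows are shifted by $\varrho/2$.
\end{lemma}

\begin{proof}
For a short ring, the weight is submultiplicative in time, and $\ww(f)\le e^{\tau E_0}\|K_\tau[f]\|_\HS=\zz(f)$.

Now let the ring be long. On a torus, the measure is a product of finite one-site measures on loops and of the positive definite kernels $\exp(-\frac1{2h\ve}\int(\phi(t,x)-\phi(t,x+\ve))^2dt)$. Hence, if $F_j$ depends on row $j$, then $Z[\prod_jF_j]=\tr(Y_1\cdots Y_k)$. Here $Y_j$ is a Hilbert--Schmidt operator associated with $F_j$, and the spatial reflection of $F_j$ corresponds to $Y_j^*$. Let $\hat F_j$ be the product of the successive reflections of $F_j$ over all $k$ rows. Since $k$ is even, $Z[\hat F_j]=\|Y_j\|_k^k$ in the Schatten norm. H\"older's inequality and the bound $\|Y\|_k\le\|Y\|_2$ give
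\begin{equation}\label{schatten}
Z\Big[\prod_jF_j\Big]\le\prod_jZ[\hat F_j]^{1/k},\qquad Z_{2\tau,\ell}[\hat F_j]\le Z_{2\tau,\ell'}[\hat F_j]^{k/2}.
\end{equation}
Let $F_j$ be the product of the $f_i$ in row $j$, and let $K=K[\prod_jF_j]$. The quantity $\tr(KK^*)^n$ is a torus integral of the above form. Apply the first inequality to it, take the $2n$-th root and let $n\to\infty$. We get $\ww(\prod_jF_j)\le\prod_j\ww(\hat F_j)^{1/k}$. Next, $\ww(\hat F_j)$ is at most the product of the $\ww(\hat f_i)$ over the blocks of row $j$. By the second inequality,
\[
\|K_\tau[\hat f_i]\|^2\le\|K_\tau[\hat f_i]\|_\HS^2\le Z_{2\tau,\ell'}[f_i^\sharp]^{k/2}.
\]
Since $\ell'/\ell=2/k$, this says $\ww(\hat f_i)^{1/k}\le\zz(f_i)$. The last claim follows from translation invariance.
\end{proof}

\section{Laplace asymptotics on small tori}\label{sec3}

The purpose of this section is to estimate $\zz$ for the events that we need. A \emph{cell} is a closed block of the form $[n,n+1]\times\text{row}$. It is \emph{$\delta$-pure with sign $\pm$} if $|A\phi\mp1|\le\delta$ on it. We say \emph{pure} for $\frac12$-pure, and \emph{impure} for its negation.

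The \emph{crossing event} $\mc C$ depends on a block $[0,T]\times\text{row}$. It requires that for every $x$ in the row there are times $T/4\le t_1<t_2\le3T/4$ with
\[
A\phi(t_1,x)\ge\tfrac12,\qquad A\phi(t_2,x)\le-\tfrac12 .
\]
Let $\mc C'$ be the part of $\mc C$ on which the average of $\phi$ over the row is $\le0$ at time $0$, or $\ge0$ at time $T$.

\begin{proposition}[No kink]\label{prop0}
For a given cell, and for every polynomial $Y$ of degree at most four in the field on it,
\begin{align}
\zz(\text{impure})&\le\exp(-c/hR^3),\label{z1}\\
\zz(\text{not $h^{2/5}$-pure})&\le\exp(-h^{-1/6}),\label{z2}\\
\zz(|Y|\ge u\|Y\|_2)&\le\exp(h^{-2}-c\sqrt u).\label{z3}
\end{align}
The norm of $Y$ refers to the Gaussian measure on $\mathbb T_{2,\ell'}$. Moreover $Z_{2T,\ell'}[1]\le3Z^0_{2T,\ell'}$.
\end{proposition}

\begin{proposition}[Two kinks]\label{prop2}
On $\mathbb T_{2T,\ell'}$,
\[
Z[\mc C^\sharp]\le(1+h^{1/10})\Big(\frac{T+4}{4}\,\lambda_*(\ell')\Big)^2Z^0,\qquad Z[\mc C'^{\,\sharp}]\le h^2\lambda_*(\ell')^2Z^0 .
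\]
\end{proposition}

\subsection{Localisation}

On a small torus define the action
\[
\mc S(u)=\int\tfrac12(\partial_tu)^2+\tfrac12(\nabla_\ve u)^2+(u-Au)^2+W(Au).
\]
It satisfies $\mc S(1+v)=\frac12\lp v,\mc Lv\rp+\int P(Av)$. In particular, the cut off measure $e^{-\hat I}d\mathbb P$ is invariant under $\phi\mapsto-\phi$.

\begin{lemma}\label{lem.ld}
Let $F$ be an event depending on $A\phi$. Let $\mc S_F$ be the infimum of $\mc S(u)$ over all $u$ such that $\|Au-A\phi\|_\infty\le R\sqrt h$ for some $\phi\in F$. Then
\[
\E[F(1+\eta)e^{-\hat I}]\le\exp\Big(-\frac{(1-h^{0.49})\,\mc S_F-h^{0.49}}h\Big).
\]
\end{lemma}

\begin{proof}
The set $\mc B=\{\|A\eta\|_\infty\le R\sqrt h\}$ has probability at least $\frac12$. Let $\mathfrak d(\eta)$ be the infimum of $\lp v,\mc Lv\rp$ over all $v$ with $\eta-v\in\mc B$. By Gaussian isoperimetry, $\mathbb P(\mathfrak d>2hu)\le e^{-u}$. Hence
\[
\E\exp\big((1-\sqrt h)\,\mathfrak d/2h\big)\le h^{-1/2}.
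\]
If $\eta-v\in\mc B$, then $|\wick{P(A\eta)}-P(Av)|\lesssim\sqrt h\,(1+|Av|^3)$. We also have
\[
\lp v,\mc Lv\rp+\int(1+|Av|^3)\lesssim1+\mc S(1+v).
\]
Therefore
\[
h\hat I(\eta)+\tfrac12(1-\sqrt h)\lp v,\mc Lv\rp\ge(1-h^{0.495})\,\mc S(1+v)-h^{0.495}.
\]
If $1+\eta\in F$, then $\mc S(1+v)\ge\mc S_F$. We take the infimum over $v$ and integrate.
\end{proof}

The next lemma is the stability estimate that goes with it.

\begin{lemma}\label{lem.stab}
(i) On $\mathbb T_{2\tau,\ell'}$,
\[
\min_\pm\|Au\mp1\|_\infty^2\le C(\tau^2+R^2)\log(1/h)\,\mc S(u).
\]

(ii) On $\mathbb T_{2T,\ell'}$, suppose that $\|Au-A\phi\|_\infty\le\frac14$ for some $\phi\in\mc C^\sharp$, and that $\mc S(u)\le2\ell'M+\delta$, where $\delta=h^{0.45}$. Then $\|Au-Q_z\|_\infty^2\lesssim\delta$ for some $z\in[T/4,3T/4]^2$.
\end{lemma}

\begin{proof}
(i) Let $\bar u$ be the mean of $u$. By the Poincar\'e inequality, $\|u-\bar u\|_2^2\le C(\tau^2+R^2)\mc S(u)$. Since $\mathrm{dist}(y,\{\pm1\})^2\le4W(y)$, the same bound holds for $\|u\mp1\|_2^2$, for one of the signs. Now apply Lemma~\ref{lem.gauss}(i).

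(ii) We start in one dimension. Let $f\in H^1(0,\theta)$ with $f(0)=0$ and $\theta\ge T/4$, and write $f=qw$. The equation $q''=q^3-q$ gives
\[
\tfrac12f'^2+W(f)=\tfrac14(1-q^4)+\tfrac12(qq'w^2)'+\tfrac12q^2w'^2+\tfrac14q^4(w^2-1)^2 .
\]
The first term on the right has integral $M/2$ over $(0,\infty)$. The second has nonnegative integral over $(0,\theta)$, because $f(t)^2/t\to0$ as $t\to0$. So
\[
\int_0^\theta\tfrac12f'^2+W(f)\ge\frac M2-e^{-cT}+\mc R,\qquad \mc R=\int_0^\theta\tfrac12q^2w'^2+\tfrac14q^4(w^2-1)^2 .
\]
Suppose that $\mc R$ is small. On $[1,\theta]$ we have $q\ge c$, so $w$ is within $C\sqrt{\mc R}$ of one of the constants $\pm1$, in $L^2$ and in $L^\infty$. For $t\le1$ we have $|w(t)-w(1)|\le C\sqrt{\mc R/t}$. Thus $f$ is within $C\sqrt{\mc R}$ of $\pm q$ in $L^2\cap L^\infty(0,\theta)$.

Now fix $x$. The function $Au(\cdot,x)$ has a zero $z_1\in[T/4,3T/4]$, lying between a time at which it is $\ge\frac14$ and a later time at which it is $\le-\frac14$. In the same way it has a zero $-z_2$ in the reflected interval. Apply the above on the four arcs that join these zeros to the two midpoints between them, and let $\mc R(x)$ be the sum of the four remainders. Since $A$ is a contraction,
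\[
\tfrac12\|\nabla_\ve u\|_2^2+\int\mc R(x)\,dx\le2\delta .
\]
Choose $x_0$ with $\mc R(x_0)\le C\delta$, and let $z$ be the corresponding pair. The signs on the four arcs are determined by continuity and by the choice of $z_1$. So $\|Au(\cdot,x_0)-Q_z\|_2^2\le C\delta$. For every $x$ we have $\|u(\cdot,x)-Au(\cdot,x_0)\|_2^2\le\ell'\|\nabla_\ve u\|_2^2$. Hence $y=u-Q_z$ satisfies $\|y\|_2^2\lesssim\delta$.

Finally, $W''\ge-1$ gives
\[
\mc S(u)\ge S_z+\int e_zy+\tfrac12\|\partial_ty\|_2^2+\tfrac12\|\nabla_\ve y\|_2^2-\tfrac12\|y\|_2^2 .
\]
With \eqref{action} this shows $\lp y,\mc Ly\rp\lesssim\delta$, and Lemma~\ref{lem.gauss}(i) completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop0}}

We use $f^\sharp\le f$, the bound \eqref{norm} and Lemma~\ref{lem.gauss}(iii). If $F$ is the event that a cell is impure, then $\mc S_F\ge cR^{-3}$ by Lemma~\ref{lem.stab}(i). So \eqref{z1} follows from Lemma~\ref{lem.ld}.

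By the same two lemmas, on either small torus, the fields with $\min_\pm\|A\phi\mp1\|_\infty>h^{1/5}$ contribute at most $\exp(-h^{-1/2})$ to $\E e^{-\hat I}$. By symmetry it remains to consider the fields with $\|A\eta\|_\infty\le h^{1/5}$. For these,
\[
-\hat I\le h^{1/6}+Ch^{-4/5}\|A\eta\|_2^2 .
\]
Since $\tr(A\mc L^{-1})\lesssim1$, we have $\E\exp(2Ch^{-4/5}\|A\eta\|_2^2)\le\exp(h^{1/6})$. This proves the bound on $Z_{2T,\ell'}[1]$. By Gaussian concentration and Lemma~\ref{lem.gauss}(i),
\[
\mathbb P(\|A\eta\|_\infty>h^{2/5})\le\exp\big(-ch^{-1/5}/\log(1/h)\big),
\]
and \eqref{z2} follows from the Cauchy--Schwarz inequality. Finally, \eqref{z3} follows from \eqref{hyper}, the bound on $\E e^{-2I}$ and the Cauchy--Schwarz inequality. \qed

\subsection{Proof of Proposition~\ref{prop2}}

By \eqref{defM1}, $\lambda_*(\ell')^2\ge\exp(-2\ell'M/h-CR)$. So by Lemma~\ref{lem.gauss}(iii) it suffices to work with $\hat I$. Call the \emph{tube} the set of $\phi$ such that $\|A\phi-Q_z\|_\infty\le h^{0.21}$ for some $z\in[T/4,3T/4]^2$. By Lemmas~\ref{lem.ld} and~\ref{lem.stab}(ii), the part of $\mc C^\sharp$ outside the tube contributes at most $\exp(-2\ell'M/h-h^{-1/2})$. This is negligible. Since $\mc C'^{\,\sharp}$ does not meet the tube, the second claim follows.

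For $\phi$ in the tube, define $s$ by $X(\phi)=X(Q_s)$. Then $|s_i-z_i|\le Th^{0.21}$. Hence $s\in[T/4-1,3T/4+1]^2$ and $\|A\phi-Q_s\|_\infty\le h^{1/5}$. We disintegrate with respect to $X$, using $dX=(2\ell')^2ds$, and then shift the field by $Q_s$. By the Cameron--Martin formula and \eqref{taylor}, the contribution of the tube is at most
\[
(2\ell')^2\int ds\;\E\Big[\delta(X(\eta))\,1_{\{\|A\eta\|_\infty\le h^{1/5}\}}\,e^{\Phi_s}\Big],
\]
where
\[
h\Phi_s=-S_s-\int e_sA\eta+\frac12\int U_s\wick{(A\eta)^2}-\int\Big(Q_s\wick{(A\eta)^3}+\frac14\wick{(A\eta)^4}\Big).
\]
On a small torus $\Xi$ acts only on the spatially constant mode, so $\lp\eta,\Xi\eta\rp\le\kappa^2\|A\eta\|_2^2$. Therefore, when $\|A\eta\|_\infty\le h^{1/5}$,
\begin{equation}\label{Phi}
\Phi_s\le-\frac{2\ell'M}h+h^{1/6}+\Big(\frac1{2h}\int U_s\wick{(A\eta)^2}-\frac1{2h}\lp\eta,\Xi\eta\rp\Big)+Ch^{-4/5}\|A\eta\|_2^2 .
\end{equation}

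Consider the Gaussian integral of the bracket in \eqref{Phi}, including $(2\ell')^2\delta(X)$. We claim that it is at most $\mc G_s$. The spatially constant mode is not affected by $A$. On the other modes, the operator $B=\mc L^{-1/2}U_s\mc L^{-1/2}$ is replaced by $B_A=\mc L^{-1/2}U_sA\mc L^{-1/2}$, and $0\le B_A\le B<1$. The function $-\log(1-y)-y$ increases on $[0,1)$. So $\det_2(1-B_A)^{-1/2}\le\det_2(1-B)^{-1/2}$. The remaining factors are $\exp(\frac12(v_r-\hat a)\int U_s)$ and $\exp(\frac12(v_\ve-a)\int U_s)$, and these are equal. This proves the claim.

Let $h\mc K$ be the covariance of the corresponding normalised Gaussian measure. By Lemma~\ref{lem.det}(i), $\mc L-U_s\ge c/T$ on the spatially constant functions with $X=0$, and $\mc L-U_s\ge cR^{-2}$ on the other modes. As $U_s\le3$, it follows that $\mc K\lesssim\mc L^{-1}$. Hence $\tr(A\mc K)\lesssim1$, and the last term of \eqref{Phi} contributes a factor at most $\exp(h^{1/6})$. We insert the value of $\mc G_s$ from Lemma~\ref{lem.det}(ii), and integrate over the square of side $T/2+2$. \qed

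\section{Upper bound on the spectral gap}\label{sec4}

Let $O(t)$ be the sign of $A\phi(t,x_0)$, for a fixed $x_0$ in row $0$. This is an odd function of $\phi(t)$, so
\begin{equation}\label{corr}
\mathbf P[O(0)O(n)]\le e^{-n\lambda}.
\end{equation}
We shall bound the left side from below, for an exponentially large integer $n$. By Lemma~\ref{lem.chess} and \eqref{z1},
\begin{equation}\label{run}
\ww(\text{$T_1$ given cells are impure})\le\exp(-cR^2/h).
\end{equation}
Note also that two consecutive cells of a row share a time slice. So they cannot be pure with opposite signs.

\subsection{Short rings}

Let $1_\pm$ be the indicator that the spatial average of $\phi$ has sign $\pm$. Then $K_T[\mc C\setminus\mc C']=1_+K_T[\mc C]1_-$ and $\|1_\pm\psi_0\|^2=\frac12$. By Proposition~\ref{prop2} and \eqref{norm},
\[
\mathbf P(\mc C)\le\tfrac12\zz(\mc C)+\zz(\mc C')\le\tfrac18T\lambda_*\,(1+CR^{-2}).
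\]
The same bound holds for the mirror image $-\mc C$.

Take $n=\lfloor R^{-2}/\lambda_*\rfloor$. Suppose that $O(0)\ne O(n)$, and that the cells starting at times $0$ and $n$ are pure. Then there are two pure cells of opposite signs with only impure cells between them. If there are at least $T_1$ of these, we use \eqref{run}. Otherwise $\mc C$ or $-\mc C$ occurs after a time translation by a multiple of $T/2-T_1$, and at most $1+n/(T/2-T_1)$ multiples are needed. Since $\ell\le4R$ and $T_1/T=R^{-2}$, we obtain
\[
\mathbf P(O(0)\ne O(n))\le\tfrac12n\lambda_*(1+CR^{-2}).
\]
Together with \eqref{corr} this gives $e^{-n\lambda}\ge1-n\lambda_*(1+CR^{-2})$. Hence $\lambda\le\lambda_*(1+CR^{-2})$.

\subsection{Long rings}\label{sec.long}

The cells $(n,j)\in\Z\times\Z/k\Z$ tile a cylinder. The common sides of neighbouring cells are the edges of the dual graph. We call a side \emph{defective} if one of its two cells is impure. A side between two rows is also called defective if the cell that straddles it, shifted by $\varrho/2$, is impure.

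If $n$ given sides are defective, then at least $n/8$ cells from one of the two systems of rows are impure, and there are at most $3^n$ possibilities for these cells. Hence
\begin{equation}\label{peierls}
\ww(\text{$n$ given sides are defective})\le\exp(-cn/hR^3).
\end{equation}

Let $\sigma(n,j)$ be the sign of the last pure cell $(n',j)$ with $n'\le n$. It exists almost surely. The sides across which $\sigma$ changes are defective. They form an even subgraph, which we decompose into simple circuits; infinite paths are excluded by \eqref{peierls}. If $\sigma(n-1,j)\ne\sigma(n,j)$, we say that the corresponding side \emph{crosses row $j$ at time $n$}. In that case cell $(n,j)$ is pure, and the preceding pure cell of the row has the opposite sign. So one of three events occurs:
\begin{equation}\label{three}
\text{a translate of $\mc C$,}\qquad\text{a translate of $-\mc C$,}\qquad\text{or $T_1$ consecutive impure cells,}
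\end{equation}
at a position determined by $(n,j)$. By Proposition~\ref{prop2} and \eqref{defM1},
\[
\zz(\mc C)\le C\big(T\lambda_*(2\varrho)\big)^{1/2}\le\mathfrak a:=\exp\big(-\varrho(M/h+M_1)+C\log(1/h)\big).
\]
For the third event in \eqref{three}, the product of the $\zz$'s is also at most $\mathfrak a$, as in \eqref{run}.

Now fix a side crossing row $0$. We cover the event that it belongs to a circuit winding around the cylinder by events of two types.
\begin{itemize}
\item[(a)] If the circuit has more than $kT_1$ sides, it contains a self-avoiding path of $kT_1$ defective sides that starts at the given side. There are at most $2\cdot3^{kT_1}$ such paths. By \eqref{peierls} their total weight is at most $\exp(-ckR^2/h)$.
\item[(b]\!\!) Otherwise, follow the circuit in the direction in which it winds, and let $n_j$ be the time of its first crossing of row $j$ in the universal cover, for $0\le j<k$. Then $\sum_j|n_{j+1}-n_j|\le kT_1$, so there are at most $(CT_1)^k$ possible sequences. For each of them, one of the events \eqref{three} occurs in every row. By Lemma~\ref{lem.chess} the total weight is at most $(CT_1\mathfrak a)^k$.
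\end{itemize}
The two bounds add up to at most
\begin{equation}\label{defmu}
\mu:=\exp\big(-\ell(M/h+M_1)+Ck\log(1/h)\big).
\end{equation}

Take $n=\lfloor1/(10\mu)\rfloor$. If $\sigma(0,0)\ne\sigma(n,0)$, then some circuit crosses row $0$ an odd number of times between these two cells. Either it is contractible and surrounds one of them, or it winds around the cylinder. The first case has probability $o(1)$ as $h\to0$, by \eqref{peierls}. The second has probability at most $n\mu$. Also, $O(n)=\sigma(n,0)$ when the cell $(n,0)$ is pure. So $\mathbf P[O(0)O(n)]\ge\frac12$, and \eqref{corr} gives $\lambda\le C\mu$.

Since $k\le\ell/R$ and $\log\ell\le C(\ell/R)\log R$, we conclude from \eqref{defM1} that, for short and for long rings,
\begin{equation}\label{upper}
\log(\lambda/\lambda_*)\le C\ell R^{-1}\log(1/h).
\end{equation}
This is the upper bound in Theorem~\ref{th1}.

\section{Lower bound on the spectral gap}\label{sec5}

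Here short and long rings are treated together. For a function $\alpha$ on $\Lambda_\ell$ put
\[
\mc N(\alpha)=\int_0^\infty\|e^{-t\omega}\alpha\|_4^4\,dt ,
\]
and call $\alpha$ \emph{tame} if $\mc N(\alpha)\le\ell h^{3/2}$. By Jensen's inequality, the spatial average of a tame function is $O(h^{3/8})$. Let $\mc T$ be the set of paths on $[0,T]$ for which $\eta=\phi-1$ has tame values at times $0$ and $T$, and satisfies $I(\eta)\ge-\ell h^{1/10}$. Let $K^0_T$ be the kernel of $e^{-TH_0}$ in the variable $\eta$. By the Feynman--Kac formula,
\begin{equation}\label{Tbound}
K_T[\mc T](1+\alpha,1+\alpha')\le e^{\ell h^{1/10}}K_T^0(\alpha,\alpha').
\end{equation}
The lower bound rests on two propositions.

\begin{proposition}[Typical paths]\label{prop.typ}
For $\psi=\psi_0$ and for $\psi=|\psi_1|$,
\[
e^{TE_0}\lp\psi,K_T[\mc T]\psi\rp\ge\tfrac12-h^{1/20}.
\]
\end{proposition}

\begin{proposition}[Insertion of a kink]\label{prop.ins}
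If $\alpha$ and $\alpha'$ are tame, then
\[
K_T(1+\alpha,-1-\alpha')\ge\tfrac12(T-4R)\,\lambda_*\,e^{-\ell h^{1/10}}K^0_T(\alpha,\alpha').
\]
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem~\ref{th1}]
Let $f=\psi_1/\psi_0$. Let $\pi(\phi,\phi')=e^{TE_0}\psi_0(\phi)K_T(\phi,\phi')\psi_0(\phi')$ be the joint density of the stationary process at times $0$ and $T$. Since $f$ is odd,
\begin{align*}
1-e^{-T\lambda}&=\frac14\iint(f(\phi)-f(\phi'))^2\pi(\phi,\phi')+(f(\phi)+f(\phi'))^2\pi(\phi,-\phi')\\
&\ge e^{TE_0}\iint|\psi_1(\phi)|\,|\psi_1(\phi')|\,\min\{K_T(\phi,\phi'),K_T(\phi,-\phi')\}.
\end{align*}
The last integrand is even in each of $\phi$ and $\phi'$. So the integral is four times its part over the pairs whose spatial averages are both positive, and this region contains the support of the kernel of $K_T[\mc T]$.

Put $\rho=\frac12(T-4R)\lambda_*e^{-2\ell h^{1/10}}$, which is less than $1$. By \eqref{Tbound} and Proposition~\ref{prop.ins}, the minimum is at least $\rho K_T[\mc T](\phi,\phi')$. Proposition~\ref{prop.typ} now gives $T\lambda\ge4\rho\,(\frac12-h^{1/20})$. Thus $\log(\lambda/\lambda_*)\ge-C\ell R^{-2}$. Together with \eqref{upper}, this proves Theorem~\ref{th1}.
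\end{proof}

\subsection{Proof of Proposition~\ref{prop.typ}}

Let $\mathbf Q(F)=e^{TE_0}\lp\psi,K_T[F]\psi\rp$. This is a symmetric measure on paths, and it is dominated by $\ww$. For both choices of $\psi$ we have the pointwise bound
\[
\psi\le e^{t\lambda}e^{-t(H-E_0)}\psi .
\]
By \eqref{upper}, $(T+k)\lambda\le h$. So $\mathbf Q$ has total mass at least $1-h$. Moreover, $\mathbf Q$ is at most twice the marginal of the analogous measure on the time interval $[-k,T+k]$, which is again dominated by $\ww$.

\emph{Step 1: a single phase.} Give each cell the sign of $A\phi$ at one of its corners. A side across which this sign changes is defective. Consider two cells in $[0,T]\times\Lambda_\ell$, and join them inside this region by a path of at most $T+k$ cells. Suppose that their signs differ. Then some contour in the interval $[-k,T+k]$ crosses the path an odd number of times. Either it is a contractible circuit around one of the two cells, or it contains $k$ consecutive sides starting on the path. By \eqref{peierls}, this has $\mathbf Q$-measure at most $\exp(-h^{-1/2})$. For a short ring we use \eqref{z1} directly.

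Let $\varsigma$ be the sign of the cell $(0,0)$, and put $\eta=\varsigma\phi-1$. With \eqref{z2} we get, for every cell $\Box$ in the region,
\begin{equation}\label{single}
\mathbf Q\big(\|A\eta\|_{L^\infty(\Box)}>h^{2/5}\big)\le\exp(-h^{-1/10}).
\end{equation}
By \eqref{z3} and symmetry, every polynomial $Y$ of degree at most four in the field on a cell satisfies
\begin{equation}\label{moments}
\|Y(\eta)\|_{L^8(\mathbf Q)}\le h^{-5}\|Y\|_2 .
\end{equation}

\emph{Step 2: the interaction.} By \eqref{moments} and Lemma~\ref{lem.gauss}(ii), $\mathbf Q|I_\Box-\hat I_\Box|\le h^{19}$. If $\|A\eta\|_{L^\infty(\Box)}\le h^{2/5}$, then $|\hat I_\Box|\lesssim h^{1/5}$. The contribution of the complementary event is negligible, by \eqref{single}, \eqref{moments} and the Cauchy--Schwarz inequality. Summing over the cells gives $\mathbf Q|I(\eta)|\lesssim\ell h^{1/5}$.

\emph{Step 3: the boundary values.} Let $\alpha$ be the value of $\eta$ at time $0$ or $T$. Note that $\mc N^{1/4}$ is a norm. We decompose
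\[
\alpha=A\alpha+\sum_{r'<r}\alpha_{r'},\qquad \alpha_{r'}=(A_{r'}-A_{2r'})\alpha ,
\]
the sum being over dyadic lengths. As in Step 2, $\mathbf Q[\mc N(A\alpha)]\le\mathbf Q\|A\alpha\|_4^4\le C\ell h^{8/5}$.

Next, $\alpha_{r'}=(1-\theta)\beta$, where $\theta$ is the translation by $r'$ and $\beta$ is the restriction of $\alpha_{r'}$ to the first halves of the blocks of length $2r'$. The operator $e^{-t\omega}(1-\theta)$ has norm at most $C\min(1,r'/t)$ on $L^2$, by Fourier transform, and at most $2$ on $L^\infty$. By interpolation,
\[
\mc N(\alpha_{r'})\le C\int_0^\infty\min(1,r'/t)^2dt\;\|\alpha_{r'}\|_4^4\le Cr'\|\alpha_{r'}\|_4^4 .
\]
By \eqref{moments}, $\mathbf Q\|\alpha_{r'}\|_4^4\le C\ell h^{-20}\log^2(1/r')$. The sum over $r'$ is empty unless $r\le h^{100}$, so its contribution is negligible. Hence $\mathbf Q[\mc N(\alpha)]\le C\ell h^{8/5}$.

By Markov's inequality and Steps 2 and 3, $\mathbf Q(\mc T\cup-\mc T)\ge1-2h^{1/20}$. The two events have the same measure. \qed

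\subsection{Proof of Proposition~\ref{prop.ins}}

We use the geometry $n=1$ of Section~\ref{sec.kink}. Let $g$ solve $\mc Lg=0$ with $g(0)=\alpha$ and $g(T)=-\alpha'$. The contribution of $\alpha$ to $g(t)$ is
\[
\sum_{j\ge0}e^{-2jT\omega}\big(e^{-t\omega}-e^{-(2T-t)\omega}\big)\alpha ,
\]
and that of $\alpha'$ is similar. Hence $\|g\|_4^4\le C\ell h^{3/2}$. By Mehler's formula,
\[
\Big|\log\frac{K^0_T(\alpha,-\alpha')}{K^0_T(\alpha,\alpha')}\Big|
=\frac2h\Big|\Big\lp\alpha,\frac{\omega}{\sinh T\omega}\alpha'\Big\rp\Big|
\le\frac{Ce^{-T}}h\|e^{-\omega}\alpha\|_2\|e^{-\omega}\alpha'\|_2\le\ell e^{-cR}.
\]

Disintegrate the integral over the paths from $1+\alpha$ to $-1-\alpha'$ with respect to $X$. Keep only the values $X=X(Q_s)+X(g)$ with $2R\le s\le T-2R$. Write $\phi=Q_s+y$ and $y=g+\eta$, where $\eta$ has Dirichlet conditions. The Cameron--Martin formula and \eqref{taylor} give
\[
\frac{K_T(1+\alpha,-1-\alpha')}{K^0_T(\alpha,-\alpha')}\ge2\ell\int_{2R}^{T-2R}ds\;
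\E\Big[\delta(X(\eta))\exp\Big(\frac1{2h}\int U_s\wick{\eta^2}+\Psi_s\Big)\Big],
\]
where
\[
h\Psi_s=-S_s-\int e_sy+\frac12\int U_s(g^2+2g\eta)-\int\Big(Q_s\wick{y^3}+\frac14\wick{y^4}\Big).
\]
Inserting the factor $\exp(-\lp\eta,\Xi\eta\rp/2h)$ only decreases the right side. By Jensen's inequality, it is then at least $\int\mc G_s\exp(\tilde\E\Psi_s)\,ds$. Here $\tilde\E$ is the centred Gaussian measure with covariance $h\mc M^{-1}$, where $\mc M=\mc L-U_s+\Xi$, conditioned on $X=0$.

Put $\Gamma(t,x)=h^{-1}\tilde\E\,\eta(t,x)^2-a$. Then
\[
\tilde\E\wick{y^3}=g^3+3h\Gamma g,\qquad\tilde\E\wick{y^4}=g^4+6h\Gamma g^2+3h^2\Gamma^2 .
\]
To estimate $\Gamma$, note that $\mc M\ge\kappa^2/2$ by Lemma~\ref{lem.det}(i). By the resolvent identity, $\mc M^{-1}-\mc L^{-1}=\mc L^{-1}Y\mc L^{-1}$ with $\|Y\|\le C\kappa^{-2}$. The diagonal of $\mc L^{-2}$ is bounded, so the diagonal of this difference is $O(\kappa^{-2})$. The conditioning affects only the spatially constant mode, whose contribution to $\Gamma$ is $O(\kappa^{-2})$. By the method of images, the diagonal of $\mc L^{-1}$ is $a+O(1+t^{-1/4}+(T-t)^{-1/4})$. Therefore $\|\Gamma\|_2^2\lesssim\ell\kappa^{-4}=\ell h^{-1/2}$.

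H\"older's inequality now gives
\[
\frac1h\int\big(|g|^3+g^4\big)+\int|\Gamma|\big(|g|+g^2\big)+h\int\Gamma^2\lesssim\ell h^{1/8}.
\]
Since $U_s\ge0$, we conclude with \eqref{action} that $-\ell M/h-\tilde\E\Psi_s\lesssim\ell h^{1/8}$. Lemma~\ref{lem.det}(ii) completes the proof. \qed

\section{The continuum limit and the mass of the kink}\label{sec6}

Let $\mc P$ be the operator induced by $\phi\mapsto-\phi$, and put
\[
Z^+=\tr e^{-LH},\qquad Z^-=\tr(\mc Pe^{-LH}).
\]
These are the integrals over paths that are periodic, respectively antiperiodic, in time with period $L$. We first estimate their ratio on the lattice.

\begin{proposition}\label{prop.twist}
If $L\ge h^{-3}$ is an integer and $\ell\ge L$, then
\[
\Big|\log\frac{Z^+}{Z^-}-\ell\Big(\frac Mh+M_1\Big)\Big|\le C\ell R^{-1}\log(1/h).
\]
\end{proposition}

\begin{proof}
The ring is long. By \eqref{schatten}, \eqref{norm} and Proposition~\ref{prop0}, $\tr e^{-2T(H-E_0)}\le C^k$. Hence $1\le e^{LE_0}Z^+\le C^k$, and it remains to estimate $e^{LE_0}Z^-$.

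\emph{Lower bound.} We have $Z^-=\iint K_T(\phi,-\phi')K_{L-T}(\phi',\phi)$. Let $\chi$ be the indicator that $\phi-1$ is tame. The operator $Y=\chi e^{-TH_0}\chi$ is positive. By Proposition~\ref{prop.ins},
\[
Z^-\ge\lambda_*e^{-\ell h^{1/10}}\tr\big(Ye^{-(L-T)H}\big)\ge\lambda_*e^{-\ell h^{1/10}}e^{-(L-T)E_0}\lp\psi_0,Y\psi_0\rp .
\]
By \eqref{Tbound} and Proposition~\ref{prop.typ}, it follows that $e^{LE_0}Z^-\ge\frac14\lambda_*e^{-2\ell h^{1/10}}$. Now use \eqref{defM1}.

\emph{Upper bound.} For an antiperiodic field define $\sigma$ as in Section~\ref{sec.long}. In a row without pure cells, choose for $\sigma$ any antiperiodic sequence of signs. The sides across which $\sigma$ changes form an even subgraph on the torus, and this subgraph crosses each row an odd number of times. So it contains a circuit that winds in the space direction. The sides of the circuit are defective, and each of its crossings of a row implies one of the events \eqref{three}. Therefore every field belongs to one of the events of types (a) and (b), for one of $L$ initial sides. Each of these events is a union of products $\prod_if_i$, as in Lemma~\ref{lem.chess}.

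Suppose that the blocks of such a product avoid a time interval of length $2T$. Then its contribution to $e^{LE_0}Z^-$ is at most
\[
\ww\Big(\prod_if_i\Big)\tr e^{-2T(H-E_0)}\le C^k\prod_i\zz(f_i).
\]
In general we choose such an interval and discard the $f_i$ whose blocks meet it. By averaging over the $L$ positions of the interval, we can arrange that at most half of the cells are discarded in case (a), and at most $4kT/L$ rows in case (b). In case (a) this only changes the constant $c$. In case (b) it costs a factor at most $\exp(C\ell T/Lh)\le e^{\ell h}$. Thus $e^{LE_0}Z^-\le LC^ke^{\ell h}\mu$, with $\mu$ as in \eqref{defmu}. Since $L\le\ell$, the proposition follows.
\end{proof}

Now take $a=a_\ve$ and let $N\to\infty$, with $h$, $\ell$ and $L$ fixed. Expanding around $\phi=0$, and changing the additive constant in $H$, we can write
\begin{equation}\label{cont}
Z^\pm=\prod_j\big(1\mp e^{-L\omega(p_j)}\big)^{-1}\;\E^\pm\exp\Big(-\frac1h\int\wick{W(\phi)-\phi^2}\Big).
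\end{equation}
Here $\E^\pm$ is the centred Gaussian measure with covariance $h\mc L^{-1}$, periodic or antiperiodic in time. We use three standard facts about $P(\varphi)_2$ theories in finite volume \cite{GRS,HK,GJ}.
\begin{itemize}
\item The expectations in \eqref{cont} converge to their continuum versions $\mc Z^\pm(L,\ell)$. Indeed, the interactions converge in $L^2$, and Nelson's bound is uniform in $N$.
\item The limit of $Z^+$ is $\tr e^{-L\mc H^+_\ell}$.
\item Exchanging the roles of space and time gives $\tr e^{-\ell\mc H^\pm_L}=\mc Z^\pm(L,\ell)\,\tr e^{-\ell\mc H^\pm_0}$, where $\mc H_0^\pm$ now refers to the interval $[0,L]$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{th2}]
The traces $\tr e^{-LH}$ converge for every $L>0$. They are the Laplace transforms of the eigenvalue counting measures, so $\lambda$ converges to the gap of $\mc H^+_\ell$. Next, write
\[
-3ma_\ve\ell=3m\ell(a_\ell-a_\ve)-\sum_j\frac{3m}{2\omega(p_j)} .
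\]
By Poisson summation, $a_\ell-a_\ve\to\pi^{-1}\sum_{j\ge1}K_0(jm\ell)$. Since $\log D+3m/\omega=O(\omega^{-3})$, dominated convergence gives $\Pi\to\Pi_\infty$. It remains to apply Theorem~\ref{th1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
As $\ve\to0$, $M_1$ converges to $F(m)+F(m/2)$, where
\[
F(y)=\frac1{2\pi}\int_\R\Big(\frac12\log\frac{\omega-y}{\omega+y}+\frac y\omega\Big)dp,\qquad\omega=\sqrt{m^2+p^2}.
\]
We have $F(0)=0$ and
\[
F'(y)=-\frac{y^2}{2\pi}\int_\R\frac{dp}{\omega(\omega^2-y^2)}=-\frac{y\arcsin(y/m)}{\pi\sqrt{m^2-y^2}} .
\]
Hence $F(m\sin\theta)=-\frac m\pi(\sin\theta-\theta\cos\theta)$. Taking $\theta=\pi/2$ and $\theta=\pi/6$ gives
\[
M_1\longrightarrow m\Big(\frac1{4\sqrt3}-\frac3{2\pi}\Big).
\]

The logarithms of the products in \eqref{cont} are $O(\ell e^{-L})$. So, letting $N\to\infty$ in Proposition~\ref{prop.twist}, we get for all $\ell\ge L$
\[
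\Big|\frac1\ell\log\frac{\mc Z^+(L,\ell)}{\mc Z^-(L,\ell)}-\frac Mh-m\Big(\frac1{4\sqrt3}-\frac3{2\pi}\Big)\Big|\le h^\gamma .
\]
Finally let $\ell\to\infty$ with $L$ fixed. Then $\tr e^{-\ell\mc H_0^\pm}\to1$, and so $-\ell^{-1}\log\mc Z^\pm(L,\ell)$ converges to $\inf\spec\mc H^\pm_L$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ai} S. Aida, Tunneling for spatially cut-off $P(\phi)_2$-Hamiltonians, J. Funct. Anal. 263 (2012).
\bibitem{BFG} J. Bellissard, J. Fr\"ohlich and B. Gidas, Soliton mass and surface tension in the $(\lambda|\phi|^4)_2$ quantum field model, Comm. Math. Phys. 60 (1978).
\bibitem{BDW} N. Berglund, G. Di Ges\`u and H. Weber, An Eyring--Kramers law for the stochastic Allen--Cahn equation in dimension two, arXiv:1604.05742.
\bibitem{BZ} E. Br\'ezin and J. Zinn-Justin, Finite size effects in phase transitions, Nuclear Phys. B 257 (1985).
\bibitem{BD1} M. Brooks and G. Di Ges\`u, Sharp tunneling estimates for a double-well model in infinite dimension, arXiv:1911.03187.
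\bibitem{BD2} M. Brooks and G. Di Ges\`u, Eyring--Kramers asymptotics for infinite-dimensional stochastic gradient systems, arXiv:2606.16083.
\bibitem{Co} S. Coleman, The uses of instantons, in: Aspects of Symmetry, Cambridge University Press, 1985.
\bibitem{DHN} R. Dashen, B. Hasslacher and A. Neveu, Nonperturbative methods and extended-hadron models in field theory II, Phys. Rev. D 10 (1974).
\bibitem{DL} G. Di Ges\`u and D. Le Peutrec, Small noise spectral gap asymptotics for a large system of nonlinear diffusions, arXiv:1506.04434.
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity I, Comm. Math. Phys. 62 (1978).
\bibitem{GST} B. Gess, K. Seong and P. Tsatsoulis, Low temperature expansion for the Euclidean $\Phi^4_2$-measure, arXiv:2404.14539.
\bibitem{GJ} J. Glimm and A. Jaffe, Quantum Physics, 2nd ed., Springer, 1987.
\bibitem{GJS} J. Glimm, A. Jaffe and T. Spencer, Phase transitions for $\varphi^4_2$ quantum fields, Comm. Math. Phys. 45 (1975).
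\bibitem{GRS} F. Guerra, L. Rosen and B. Simon, The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics, Ann. of Math. 101 (1975).
\bibitem{Ha} E. M. Harrell, Double wells, Comm. Math. Phys. 75 (1980).
\bibitem{HS1} B. Helffer and J. Sj\"ostrand, Multiple wells in the semi-classical limit I, Comm. Partial Differential Equations 9 (1984).
\bibitem{HS2} B. Helffer and J. Sj\"ostrand, Semiclassical expansions of the thermodynamic limit for a Schr\"odinger equation II. The double well case, Helv. Phys. Acta 65 (1992).
\bibitem{HK} R. H{\o}egh-Krohn, Relativistic quantum statistical mechanics in two-dimensional space-time, Comm. Math. Phys. 38 (1974).
\bibitem{Ka} M. Kac, Mathematical mechanisms of phase transitions, Brandeis Lectures 1966, Gordon and Breach, 1968.
\bibitem{LM} L. Lassoued and P. Mironescu, Ginzburg--Landau type energy with discontinuous constraint, J. Anal. Math. 77 (1999).
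\bibitem{Le} M. Ledoux, Isoperimetry and Gaussian analysis, Lecture Notes in Math. 1648, Springer, 1996.
\bibitem{Mu} G. M\"unster, Tunneling amplitude and surface tension in $\phi^4$-theory, Nuclear Phys. B 324 (1989).
\bibitem{Si1} B. Simon, Correlation inequalities and the mass gap in $P(\phi)_2$ I, Comm. Math. Phys. 31 (1973).
\bibitem{Si2} B. Simon, Semiclassical analysis of low lying eigenvalues II. Tunneling, Ann. of Math. 120 (1984).
\bibitem{Si3} B. Simon, Trace Ideals and Their Applications, 2nd ed., Amer. Math. Soc., 2005.
\bibitem{St} D. M. A. Stuart, Hamiltonian quantization of solitons in the $\phi^4_{1+1}$ quantum field theory, arXiv:1904.02588.
\end{thebibliography}

\end{document}
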